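\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\Pac}{\mathscr P}
\newcommand{\weakstar}{\overset{*}\rightharpoonup}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\card}{Card}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sys}{sys}
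\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}

\title{Equidistribution of packets of divergent flats\\ in the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The divergent orbits of the diagonal group in $\SL_n(\RR)/\SL_n(\ZZ)$ fall into finite packets, analogous to those of Duke's theorem. For every $n\geq3$, we prove that a sequence of packets equidistributes if and only if no subsequence splits, up to bounded index, along a partition of the coordinates. Nothing is assumed on the type of the packets or on the primes dividing their discriminants, and the scaling factor is the volume of an explicit polytope. For cyclic packets, we also obtain a sparse equidistribution theorem and, in prime level, the analog of the mixing conjecture of Michel and Venkatesh.\footnote{{\bf Keywords:} equidistribution, counting, divergent orbit, torus packet, Duke's theorem, measure rigidity, joinings. {\bf AMS codes:} 37A17, 22E40, 11H06, 37A44.}
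\end{abstract}

\section{Introduction}\label{sec:intro}

Let $n\geq3$, let $G=\SL_n(\RR)$, and let $X=G/\SL_n(\ZZ)$ be the space of lattices of covolume $1$ in $\RR^n$, with its invariant probability measure $m_X$. For $s$ in $\aaa=\{s\in\RR^n:\sum s_i=0\}$, let $a_s=\diag(e^{s_1},\dots,e^{s_n})$, and let $A$ be the group of these matrices. An orbit $A\La$ is a {\it divergent flat} if the map $s\mapsto a_s\La$ is proper. By a theorem of Margulis (see \cite{TW}), this happens exactly when $\La$ is {\it split}, that is, has a nonzero vector on every coordinate axis. Divergent flats come in finite packets, and our purpose is to decide which sequences of packets equidistribute.

In rank one, Parkkonen, Paulin and Sayous \cite{PPS} proved that the divergent geodesics of complexity at most $T$ equidistribute, and found the scaling factor. In arithmetic situations one hopes for a statement about a single packet, as in Duke's theorem on closed geodesics. David and Shapira obtained it for $n=2$ in \cite{DS1}. For $n\geq3$ they obtained it in \cite{DS2} for one type of packet, the cyclic packets described below, even allowing arbitrary subfamilies of almost full logarithmic size. A version in positive characteristic, with its scaling factor, is due to Dang, Paulin and Sayous \cite{DPS}. A cyclic packet fills up most of the rational points of given denominator on a closed horosphere, and this forces maximal entropy. General packets are much sparser, and to our knowledge their equidistribution was open for every $n\geq3$. For packets of compact flats, the cubic case is due to Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}, and the recent preprints \cite{OA1,OA2} treat fields of prime degree at least $5$ and primitive quartic fields.

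We need some notation. A subset $I$ of $[n]=\{1,\dots,n\}$ is {\it proper} if $\emptyset\neq I\neq[n]$. For a split lattice $\La\in X$, the group $\La_I=\La\cap\RR^I$ is a lattice in $\RR^I$. The {\it discriminant} of $\La$ is the index $d$ in $\La$ of $M=\bigoplus_i\La_{\{i\}}$. The group $((\ZZ/d\ZZ)^\times)^n$ acts coordinatewise on $d^{-1}M/M$, hence on the lattices between $M$ and $d^{-1}M$. The orbit $\Pac(\La)$ of $\La$ is its {\it packet}. Its elements lie on distinct divergent flats. We define the {\it gluing index} and the {\it core} of $\La$ by
\begin{align*}
\iota(\La)&=\min_{I\text{ proper}}\ [\La:\La_I\oplus\La_{[n]\smallsetminus I}]\,,\\
\Pi(\La)&=\{s\in\aaa:\ \covol\big((a_s\La)_I\big)\geq1\text{ for every proper }I\}\,.
\end{align*}
Both depend only on the packet. The core is a compact convex polytope, and it plays the part of the compact core of a divergent geodesic in \cite{PPS}. We endow $\aaa$ with the measure $ds=ds_1\cdots ds_{n-1}$, and write $\Leb_\La$ for its image by $s\mapsto a_s\La$. This is an infinite, locally finite measure on $X$. Convergence against continuous functions with compact support is written $\weakstar$.

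\medskip\noindent{\bf Example.}
For $q\geq2$ and $c\in((\ZZ/q\ZZ)^\times)^n$, let
\[
\La_q(c)=q^{1/n}\big(\ZZ^n+\ZZ\,\tfrac cq\big)\,.
\]
These $\varphi(q)^{n-1}$ lattices form the {\it cyclic packet} of level $q$. Its gluing index is $q$, and its core is a simplex of volume $(\ln q)^{n-1}/(n-1)!$.

More generally, let $q$ be prime and let $C\subset\FF_q^n$ be a linear code of dimension $k$, with $0<k<n$, which is not a direct sum along a partition of the coordinates. Then $q^{k/n}(\ZZ^n+q^{-1}C)$ has gluing index at least $q$. Its core is a translate of $\ln q$ times the base polytope of the matroid of $C$. Its packet is obtained by rescaling the coordinates of $C$, so it involves only $(q-1)^{n-1}$ of the roughly $q^{k(n-k)}$ codes of dimension $k$.

\medskip
Our main result states that the only obstruction to equidistribution is the obvious one.

\begin{theo}\label{theo:main}
Let $n\geq3$ and let $(\La_j)$ be a sequence of split lattices in $X$.

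\smallskip\noindent(1) If $\iota(\La_j)\to+\infty$, then
\[
\frac1{\card\Pac(\La_j)\ \vol\Pi(\La_j)}\ \sum_{\La\in\Pac(\La_j)}\Leb_\La\quad\weakstar\quad m_X\,.
\]
Moreover, for all $\phi\in C_c(X)$ and $\eps>0$, the proportion of $\La\in\Pac(\La_j)$ such that $\big|\Leb_\La(\phi)/\vol\Pi(\La_j)-m_X(\phi)\big|>\eps$ tends to $0$.

\smallskip\noindent(2) Conversely, if some positive multiples of the measures $\sum_{\La\in\Pac(\La_j)}\Leb_\La$ converge to $m_X$, then $\iota(\La_j)\to+\infty$.
\end{theo}

Summing over packets gives a higher rank counterpart of \cite[Theo.~1.1]{PPS}, which holds for each discriminant separately. Let $\Div(d)$ be the finite set of divergent flats of discriminant $d$.

\begin{coro}\label{coro:count}
Let $n\geq3$. As $d\to+\infty$ and $T\to+\infty$ respectively, we have
\[
\frac{(n-1)!}{\card\Div(d)\ (\ln d)^{n-1}}\sum_{A\La\in\Div(d)}\Leb_\La\ \weakstar\ m_X\,,
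\qquad
\sum_{d\leq T}\card\Div(d)\sim\frac{\zeta(2)\cdots\zeta(n)}{n\,\zeta(n)^n}\;T^n\,.
\]
\end{coro}

The scheme of the proof is that of \cite{ELMV}: counting lattice points prevents escape of mass and gives positive entropy, and then the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL} applies. Two new ingredients make it work in full generality. The first is a mean value formula, with a power saving, which is uniform over all packets (Section \ref{sec:boxes}). The second rules out the intermediate homogeneous measures that exist when $n$ is composite (Section \ref{sec:criterion}). Extra invariance at a finite place usually requires a congruence condition of Linnik type. We observe that a coordinate projector has rank one, and that this provides a suitable symmetry at every prime, whether or not it divides the discriminant.

This symmetry involves a single coordinate, which allows us to treat families much smaller than a packet. Michel and Venkatesh \cite{MV} raised the problem of the equidistribution of such families for $n=2$. For $b=(b_2,\dots,b_n)\in((\ZZ/q\ZZ)^\times)^{n-1}$, let $z(b)\leq q$ be the minimum of $\prod_{i=2}^n\max\{1,|x_i|\}$ over the nonzero $x\in\ZZ^{n-1}$ with $\sum_{i=2}^n b_ix_i\equiv0\bmod q$.

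\begin{theo}\label{theo:sparse}
Let $n\geq3$. Let $q\to+\infty$ along integers with a bounded number of distinct prime factors, and let $b$ depend on $q$. Then
\[
\frac{(n-1)!}{\varphi(q)\,(\ln q)^{n-1}}\sum_{t\in(\ZZ/q\ZZ)^\times}\Leb_{\La_q(t,b)}\ \weakstar\ m_X
\qquad\text{if and only if}\qquad\frac{\ln z(b)}{\ln q}\to1\,.
\]
\end{theo}

These families contain $\varphi(q)$ of the $\varphi(q)^{n-1}$ flats of the packet. Theorem \ref{theo:sparse} is a special case of Theorem \ref{theo:onecoord}, in which the lattices need not be split.

Our last result is a higher rank split analog of the mixing conjecture of \cite{MV}. For work on $n=2$, see \cite{Kha} and, in the split case, \cite{BM}. Let $q$ be prime. For $\lambda\in\FF_q^\times$, let $\hgt(\lambda)$ be the minimum of $\max\{|x|,|y|\}$ over the integers $x,y$ prime to $q$ with $x\equiv\lambda y\bmod q$. For $u\in(\FF_q^\times)^n$, let $\hgt(u)=\max_{i,l}\hgt(u_i/u_l)$. We write $\Leb_{\La^1,\dots,\La^k}$ for the image of $ds$ by $s\mapsto(a_s\La^1,\dots,a_s\La^k)$.

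\begin{theo}\label{theo:mixing}
Let $n\geq3$ and $k\geq2$. Let $q\to+\infty$ along primes, and let $u^1,\dots,u^k\in(\FF_q^\times)^n$ depend on $q$. Then
\[
\frac{(n-1)!}{(q-1)^n\,(\ln q)^{n-1}}\sum_{c\in(\FF_q^\times)^n}\Leb_{\La_q(cu^1),\dots,\La_q(cu^k)}\quad\weakstar\quad m_X^{\otimes k}
\]
if and only if $\hgt(u^\alpha/u^\beta)\to+\infty$ for all $\alpha\neq\beta$.
\end{theo}

Since they rely on measure classification, these theorems come without error terms. Our method does not cover semisimple groups other than $\SL_n$.

\section{Background on the space of lattices}\label{sec:background}

We use the supremum norm on $\RR^n$, and $\sys\La$ is the least norm of a nonzero vector of $\La$. Constants may always depend on $n$. By Mahler's criterion, the sets $\{\sys\geq\eps\}$ are compact. We have $m_X\{\sys<\eps\}\gg\eps^n$ for small $\eps$. Every $a_s$ with $s\neq0$ is mixing for $m_X$. The duality $\La\mapsto\La^*$ preserves $m_X$, and $(a_s\La)^*=a_{-s}\La^*$. For $R>0$, the set $Z_R$ of lattices with a nonzero vector of norm at most $R$ in some coordinate hyperplane is closed and $m_X$-null.

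We use two rigidity theorems.

\begin{theo}[{\cite[Theo.~1.3]{EKL}}]\label{theo:EKL}
Let $n\geq3$. Let $\mu$ be an $A$-invariant ergodic probability measure on $X$, for which some element of $A$ has positive entropy. Then $\mu$ is the $L$-invariant probability measure on a closed orbit of a closed connected subgroup $L$ of $G$ containing $A$.
\end{theo}

\begin{theo}[{special case of \cite[Theo.~1.4]{EL}}]\label{theo:EL}
Let $n\geq3$ and let $A'$ be a lattice in $A$. Let $\mu$ be a probability measure on $X^k$ with all marginals equal to $m_X$, which is invariant and ergodic under the diagonal action of $A'$. Then $\mu$ is the $L$-invariant probability measure on a closed orbit of a closed subgroup $L$ of $G^k$ with finitely many connected components.
\end{theo}

We now define twists. Let $\pi_I$ be the projection onto $\RR^I$, and $e_i=\pi_{\{i\}}$. A lattice $\La$ of any covolume is {\it rational along $i$} if $e_i$ preserves $\QQ\La$. We then set $q_i(\La)=[e_i\La:\La\cap e_i\RR^n]$. A lattice in $\QQ\La$ is determined by its completions, and we write $\La_p=\La\otimes\ZZ_p$. The {\it $i$-th twist} of $\La$ by $t=(t_p)\in\widehat\ZZ^\times=\prod_p\ZZ_p^\times$ is the lattice in $\QQ\La$ with completions
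\[
(1+(t_p-1)e_i)\,\La_p\,.
\]
It depends only on $t$ modulo $q_i(\La)$. Twisting preserves the covolume and $q_i$, and commutes with invertible diagonal matrices.

A lattice is split if and only if it is rational along every $i$. Its twists then define an action of $(\widehat\ZZ^\times)^n$ whose orbits are the packets. This action commutes with the operations $\La\mapsto\La_I$ and $\La\mapsto\pi_I\La$, so it preserves the covolumes of these lattices.

\section{Generalities on divergent flats}\label{sec:core}

For a split lattice $\La\in X$, let $v(I)=\ln\covol\La_I$, with $v(\emptyset)=v([n])=0$, and let
\[
\delta(\La)=\min_{I\text{ proper}}v(I)\,.
\]
With $s(I)=\sum_{i\in I}s_i$, we have $\delta(a_s\La)=\min_I(v(I)+s(I))$. This is a concave function of $s$, and $\Pi(\La)$ is the set where it is nonnegative. Such polytopes go back to Arthur \cite{Art}, and are used for translates of a fixed divergent flat in \cite{SZ}. Note that
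\begin{equation}\label{eq:glue}
[\La:\La_I\oplus\La_{[n]\smallsetminus I}]=[\pi_I\La\oplus\pi_{[n]\smallsetminus I}\La:\La]=e^{v(I)+v([n]\smallsetminus I)}\,.
\end{equation}

\begin{lemm}\label{lem:layer}
Let $\rho=\frac1{n!}\ln\iota(\La)$. If $0<R\leq\rho$, then $\vol\Pi(\La)>0$ and
\[
\vol\{s\in\aaa:-R\leq\delta(a_s\La)<R\}\ll\frac R\rho\,\vol\Pi(\La)\,.
\]
\end{lemm}

\begin{proof}
For all $I,J$, the lattice $\pi_{I\smallsetminus J}\La_I$ is contained in $\pi_{I\smallsetminus J}\La_{I\cup J}$. Comparing covolumes gives $v(I\cup J)+v(I\cap J)\leq v(I)+v(J)$.

For a permutation $\sigma$ of $[n]$, let $J_k=\sigma\{1,\dots,k\}$, and define $s^\sigma\in\aaa$ by $s^\sigma(J_k)=-v(J_k)$ for all $k$. If $\sigma(k)\in I$, then
\[
-s^\sigma_{\sigma(k)}=v(J_k)-v(J_{k-1})\leq v(I\cap J_k)-v(I\cap J_{k-1})\,.
\]
Summing over these $k$ gives $v(I)+s^\sigma(I)\geq0$. If $I$ is proper and $[n]\smallsetminus I$ is one of the $J_k$, then $v(I)+s^\sigma(I)\geq\ln\iota(\La)$ by Equation \eqref{eq:glue}. Hence the barycenter $s^0$ of the $n!$ points $s^\sigma$ satisfies $\delta(a_{s^0}\La)\geq\rho$. In particular, $\Pi(\La)$ has nonempty interior.

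By concavity, the image of $\Pi(\La)$ by the homothety of center $s^0$ and ratio $1-R/\rho$ is contained in $\{s:\delta(a_s\La)\geq R\}$. Its image by the homothety of ratio $1+R/\rho$ contains $\{s:\delta(a_s\La)\geq-R\}$. The result follows.
\end{proof}

Translating $s$ by a fixed vector changes $\delta(a_s\La)$ by a bounded amount. So if $\iota(\La_j)\to+\infty$, the cores $\Pi(\La_j)$ form a F{\o}lner sequence in $\aaa$.

Let $\phi\in C_c(X)$. By the theorems of Minkowski and Mahler, there exists $R$ such that $\phi$ vanishes on the split lattices with $\delta<-R$. Hence Lemma \ref{lem:layer} gives, when $\iota(\La)$ is large enough,
\begin{equation}\label{eq:core}
\frac{\Leb_\La(\phi)}{\vol\Pi(\La)}=\frac1{\vol\Pi(\La)}\int_{\Pi(\La)}\phi(a_s\La)\,ds+O_\phi\Big(\frac1{\ln\iota(\La)}\Big)\,.
\end{equation}

\section{Divergent flats and lattice points in boxes}\label{sec:boxes}

Let $\La$ be a split lattice in $\RR^k$, of any covolume. For $x\in\RR^k$, let $w_\La(x)$ be the proportion of the lattices in its packet which contain $x$. Let $D(\La)=[\bigoplus_ie_i\La:\La]$. For $y\in\;]0,+\infty[^k$, let $\mathbf 1_y$ be the characteristic function of $y_1\ZZ\times\dots\times y_k\ZZ$. These functions are linearly independent: evaluate a relation at a point $y$ of its support with $y_1\cdots y_k$ minimal.

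\begin{lemm}\label{lem:coeff}
There is a unique finitely supported function $c_\La$ with $w_\La=\sum_yc_\La(y)\mathbf 1_y$. It satisfies
\[
\sum_y|c_\La(y)|\,(y_1\cdots y_k)^{-1/2}\ll_k(\covol\La)^{-1/2}\,D(\La)^{-1/(4k)}\,.
\]
\end{lemm}

\begin{proof}
Both sides scale in the same way under positive diagonal matrices. So we may assume that $\La\subset\ZZ^k$ projects onto $\ZZ$ in each coordinate. Then $\covol\La=D(\La)=\prod_pD_p$, where $D_p=[\ZZ_p^k:\La_p]$.

For $l\in\NN^k$, let $|l|=\sum l_i$, and let $w_p(l)$ be the proportion of the $x\in\ZZ_p^k$ with valuations $l_1,\dots,l_k$ that belong to $\La_p$. Extend $w_p$ by $0$ to $\ZZ^k$, and let
\[
c_p(l)=\sum_{\epsilon\in\{0,1\}^k}(-1)^{|\epsilon|}\,w_p(l-\epsilon)\,.
\]
The number $w_p(l)$ does not depend on $l_i$ once $p^{l_i}\geq D_p$. So $c_p$ is finitely supported, and it is the Dirac mass at $0$ if $D_p=1$.

The group $(\ZZ_p^\times)^k$ is transitive on the vectors with given valuations. Hence, for $x\in\ZZ^k$, the number $w_\La(x)$ is the product of the values of the $w_p$ at the $p$-adic valuations of $x$, where a zero coordinate is given any large valuation. By M\"obius inversion, $c_\La$ is supported on vectors of positive integers and is the corresponding product of the $c_p$. Thus the sum to be bounded is $\prod_{p\mid D(\La)}S_p$, where
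\[
S_p=\sum_l|c_p(l)|\,p^{-|l|/2}\leq2^k\sum_lw_p(l)\,p^{-|l|/2}\,.
\]

The set $\La_p$ has Haar measure $D_p^{-1}$, and each coordinate of a random element of $\La_p$ is uniform in $\ZZ_p$. So the part of $\La_p$ with valuations $l$ has measure at most $D_p^{-1}p^{-\max_il_i}\leq D_p^{-1}p^{-|l|/k}$. The set of all vectors with valuations $l$ has measure at least $2^{-k}p^{-|l|}$. With $\theta=\frac12+\frac1{2k}\leq1$, we obtain
\[
w_p(l)\leq\min\big\{1,\ 2^kD_p^{-1}p^{|l|(1-1/k)}\big\}\leq2^kD_p^{-\theta}\,p^{\theta|l|(1-1/k)}\,.
\]
Since $\theta(1-\frac1k)=\frac12-\frac1{2k^2}$, this gives $S_p\leq C_kD_p^{-\theta}$ for a constant $C_k$. Finally, $\prod_{p\mid D}C_k\ll_kD^{1/(4k)}$ for every positive integer $D$.
\end{proof}

The next result is a substitute for Siegel's mean value formula on a single packet.

\begin{prop}\label{prop:mean}
Let $B=\prod_i[-Y_i,Y_i]$ with $Y_i>0$. For every split $\La\in X$ with $\delta(\La)\geq0$, we have
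\[
\frac1{\card\Pac(\La)}\sum_{\La'\in\Pac(\La)}\card(\La'\cap B)=1+\vol B+O_B\big(e^{-\delta(\La)/(2n)}\big)\,.
\]
\end{prop}

\begin{proof}
For $x\geq0$, write $2\lfloor x\rfloor+1=1+2x+r(x)$, so that $|r(x)|\leq2\sqrt x$. The left hand side equals
\[
\sum_yc_\La(y)\prod_{i=1}^n\Big(1+\frac{2Y_i}{y_i}+r\Big(\frac{Y_i}{y_i}\Big)\Big)=\sum_{I\cap J=\emptyset}T_{I,J}\,,
\quad\text{where}\quad
T_{I,J}=\sum_yc_\La(y)\prod_{i\in I}\frac{2Y_i}{y_i}\prod_{i\in J}r\Big(\frac{Y_i}{y_i}\Big)\,.
\]
Fix disjoint sets $I,J$, and let $M=\pi_J(\La_{I\cup J})$. This is a split lattice in $\RR^J$ of covolume $e^{v(I\cup J)-v(I)}$.

In the identity $w_\La=\sum c_\La(y)\mathbf 1_y$, set the coordinates outside $I\cup J$ equal to $0$ and fix $x_J\in\RR^J$. Sum over $x_I$ in a large cube of $\RR^I$, divide by its volume, and let the cube grow. For $\La'\in\Pac(\La)$, the fiber of $\La'_{I\cup J}$ above $x_J$ is either empty or a coset of $\La'_I$. So the left hand side tends to $e^{-v(I)}w_M(x_J)$. By the uniqueness in Lemma \ref{lem:coeff}, for every $y'$ we have
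\[
\sum_{y\,:\;y_J=y'}c_\La(y)\prod_{i\in I}y_i^{-1}=e^{-v(I)}\,c_M(y')\,.
\]
When $J=\emptyset$, the right hand side is to be read as $e^{-v(I)}$. In particular $T_{\emptyset,\emptyset}=1$ and $T_{[n],\emptyset}=\vol B$. In general, Lemma \ref{lem:coeff} applied to $M$ gives
\[
|T_{I,J}|\ll_Be^{-(v(I)+v(I\cup J))/2}\,D(M)^{-1/(4n)}\,,
\]
with $D(M)=1$ if $J=\emptyset$. If $I$ or $I\cup J$ is proper, this is at most $e^{-\delta(\La)/2}$. The only remaining term is $T_{\emptyset,[n]}$. There $M=\La$, and $D(\La)\geq e^{2\delta(\La)}$ by Equation \eqref{eq:glue}.
\end{proof}

\section{A criterion for equidistribution}\label{sec:criterion}

\begin{prop}\label{prop:criterion}
Let $n\geq3$ and let $(\nu_j)$ be probability measures on $X$ with the following properties.
\begin{enumerate}
\item[(a)] Each $\nu_j$ is carried by lattices that are rational along $1$, and is invariant under the first twist by every $t\in\widehat\ZZ^\times$.
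\item[(b)] For every $s\in\aaa$, the total variation of $(a_s)_*\nu_j-\nu_j$ tends to $0$.
\item[(c)] There exists $C$ such that, for all $\eps\in\;]0,1]$ and $w\in[1,+\infty[^n$, we have
\[
\limsup_j\nu_j\{\sys\leq\eps\}\leq C\eps^n\,,\qquad\limsup_j\nu_j\{\La:\La\cap(w+\,]0,\eps[^n)\neq\emptyset\}\leq C\eps^n\,.
\]
\end{enumerate}
Then $\nu_j\weakstar m_X$.
\end{prop}

\begin{proof}
By (c), the sequence is tight. Up to extraction, it converges to a probability measure $\mu$, which is $A$-invariant by (b). The second condition in (c) concerns open subsets of $X$, so
\begin{equation}\label{eq:cube}
\mu\{\La:\La\cap(w+\,]0,\eps[^n)\neq\emptyset\}\leq C\eps^n\,.
\end{equation}
Let us prove that $\mu=m_X$. Steps 1 and 2 follow \cite{ELMV} and \cite{LW}, and are included for completeness.

\medskip\noindent{\bf Step 1.}
Let $a=a_s$ with $c=\min_{i\neq l}|s_i-s_l|>0$. Let us prove that $a$ has positive entropy for almost every $A$-ergodic component of $\mu$.

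Fix a right-invariant Riemannian distance on $G$, and let $B_\eta$ be the closed ball of radius $\eta$ around the identity. We only consider $\eta\leq1$ so small that the elements of $B_\eta$ are within $\frac12$ of the identity in each entry. For $x\in X$, let
\[
B_N(x)=\{gx:\ a^iga^{-i}\in B_\eta\text{ for all }|i|\leq N\}\,.
\]
We first check that, for every compact subset $\Omega$ of $X$ and all large $N$,
\begin{equation}\label{eq:bowen}
\forall\,x\in\Omega,\qquad\mu(B_N(x))\ll_\Omega e^{-cN}\,.
\end{equation}
The lattice $x$ has a vector $w$ of norm $O_\Omega(1)$ with all coordinates at least $3$. If $g$ is as in the definition of $B_N(x)$, its off-diagonal entries are $O(e^{-cN})$, and $\det g=1$. Hence $gw$ lies in a bounded part of $[\frac54,+\infty[^n$, and the product of its coordinates is $w_1\cdots w_n+O_\Omega(e^{-cN})$. This region is covered by $O_\Omega(e^{(n-1)cN})$ open cubes of side $e^{-cN}$. So Equation \eqref{eq:cube} implies Equation \eqref{eq:bowen}.

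Assume for a contradiction that the components of zero entropy have positive total mass. Their normalized average is an $a$-invariant probability measure $\nu$ of zero entropy, bounded by a multiple of $\mu$. Let $\lambda\geq1$ be a Lipschitz constant for the conjugation by $a$. Let $M\geq1$ be such that, for every $\eta\leq1$, any subset of $G$ of diameter at most $\lambda\eta$ is a union of $M$ sets of diameter at most $\eta$. Choose $\theta\in\;]0,\frac18[$ with $\theta+12\,\theta\ln M<c$. Choose a compact set $\Omega$ with $\nu(\Omega)\geq1-\theta$, then $\eta$ such that $g\mapsto gx$ is injective on $B_{2\lambda\eta}$ for every $x\in\Omega$.

Let $\mathscr Q$ be a finite partition of $X$, made of $X\smallsetminus\Omega$ and of subsets of $\Omega$ in which any two points differ by an element of $B_\eta$. Consider the atoms $Q$ of $\bigvee_{i=0}^{2N}a^{-i}\mathscr Q$, and call a time $i\in\{0,\dots,2N\}$ {\it bad} for $Q$ if $a^iQ\subset X\smallsetminus\Omega$. Since the entropy is zero, the atoms with $\nu(Q)<e^{-\theta N}$ have total mass $o(1)$. Those with more than $12\,\theta N$ bad times have total mass at most $\frac14$. Those for which $0$ or $N$ is bad have total mass at most $2\theta$. For $N$ large, we may thus fix an atom $Q$ of none of these three kinds.

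Fix $x\in Q$ and write each $y\in Q$ as $g_yx$ with $g_y\in B_\eta$. Say that $Q'\subset Q$ is {\it $i$-small} if $\{a^lg_ya^{-l}:y\in Q'\}$ has diameter at most $\eta$ for $0\leq l\leq i$. By the injectivity, $Q$ is $0$-small. If $Q'$ is $i$-small, then for $y,y'\in Q'$ the element $h=a^{i+1}g_yg_{y'}^{-1}a^{-i-1}$ lies in $B_{\lambda\eta}$ and sends $a^{i+1}y'$ to $a^{i+1}y$. If $i+1$ is not bad, the injectivity forces $h\in B_\eta$, so $Q'$ is $(i+1)$-small. In any case, $Q'$ is a union of $M$ sets that are $(i+1)$-small.

Hence $Q$ is a union of at most $M^{12\theta N}$ sets that are $2N$-small. The image of each one by $a^N$ lies in some $B_N(x')$ with $x'\in\Omega$. Equation \eqref{eq:bowen} then gives $e^{-\theta N}\ll M^{12\theta N}e^{-cN}$, with a constant independent of $N$. This contradicts the choice of $\theta$.

\medskip\noindent{\bf Step 2.}
Let $\mathscr K$ be the countable set of real diagonal matrices whose minimal polynomial over $\QQ$ lies in $\ZZ[Y]$, is irreducible and has degree at least $2$. Let us prove that almost every ergodic component of $\mu$ either equals $m_X$ or is carried by $\{\La:\kappa\La\subset\La\}$ for some $\kappa\in\mathscr K$.

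By Step 1 and Theorem \ref{theo:EKL}, the component is the invariant probability measure on an orbit $Lx=L/\Delta$, with $L$ connected and containing $A$. The Lie algebra of $L$ is spanned by $\aaa$ and by the elementary matrices $E_{il}$ it contains. Regard the corresponding pairs $(i,l)$ as the edges of an oriented graph on $[n]$. Since $L$ has a lattice, it is unimodular. So every vertex has as many incoming as outgoing edges, and every edge lies on a cycle. Taking brackets shows that each connected component of the graph is complete. Therefore either $L=G$, or $L$ is block diagonal with at least two blocks.

In the second case, the commutant of $\Delta$ in $M_n(\RR)$ has dimension at least $2$. As $\Delta$ preserves the lattice $x$, this commutant is spanned by endomorphisms of $x$. Let $\kappa$ be a nonscalar one. The map $g\Delta\mapsto g\kappa g^{-1}$ sends our measure to a probability measure on $M_n(\RR)$ invariant under conjugation by $A$. By Poincar\'e recurrence, it is carried by diagonal matrices. By continuity and connectedness, $\kappa$ is diagonal and commutes with $L$. So $\kappa$ preserves every lattice in $Lx$.

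If the minimal polynomial of $\kappa$ were reducible, the kernel of a polynomial in $\kappa$ would be a proper coordinate subspace $\RR^I$ that is rational for all these lattices. The function $\La\mapsto\ln\covol\La_I$ would then be translated by $s(I)$ under $a_s$. This is impossible on a probability space, so $\kappa\in\mathscr K$.

\medskip\noindent{\bf Step 3.}
Let us prove that $\mu\{\La:\kappa\La\subset\La\}=0$ for every $\kappa\in\mathscr K$. By Step 2, this will complete the proof.

Let $f$ be the minimal polynomial of $\kappa$. Its Galois group acts transitively on at least two roots, so it has an element without fixed point. By the Frobenius density theorem, there is a prime $p$ such that $f$ has no root in $\QQ_p$.

For an integer $r\geq1$, let $\mathscr R_r$ be the set of $(\La,\La^\dagger)\in X^2$ for which there is an integer $u\in[-r,1]$ such that
\begin{equation}\label{eq:cyclic}
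(\La+\La')/\La\ \text{ is cyclic of order }p^r,\qquad\text{where }\La'=\diag(p^u,1,\dots,1)\,\La^\dagger\,.
\end{equation}
Comparing covolumes gives $[\La+\La':\La']=p^{r+u}$, so that
\begin{equation}\label{eq:commens}
p^{r+1}\La\subset\La'\subset p^{-r}\La\,.
\end{equation}
Thus each $\La$ admits finitely many $\La'$. The condition on $(\La,\La')$ is $G$-invariant, so $\mathscr R_r$ is closed.

\medskip\noindent{\bf Claim.} There is a probability measure on $\mathscr R_r$ whose two marginals equal $\mu$.

\smallskip
Let $\La$ be rational along $1$, and let $k\geq0$ be the $p$-adic valuation of $q_1(\La)$. Set $\tau=1+p^{k-r}$. Its $p$-adic valuation $u$ lies in $[-r,1]$. Define $t\in\widehat\ZZ^\times$ by $t_p=\tau p^{-u}$ and $t_\ell=p^{-u}$ for the primes $\ell\neq p$, and let $\La^\dagger$ be the first twist of $\La$ by $t$. The lattice $\La'=\diag(p^u,1,\dots,1)\La^\dagger$ has the same completions as $\La$ away from $p$, and $\La'_p=(1+p^{k-r}e_1)\La_p$. Hence
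\[
(\La+\La')/\La\simeq(\La_p+p^{k-r}e_1\La_p)/\La_p\simeq p^{k-r}\ZZ_p/p^k\ZZ_p\,,
\]
since $e_1\La_p$ has rank one and meets $\La_p$ in $p^ke_1\La_p$. So $(\La,\La^\dagger)\in\mathscr R_r$. The element $t$ depends only on $k$, which is invariant under twisting. By (a), the map $\La\mapsto\La^\dagger$ therefore preserves $\nu_j$. The images of the $\nu_j$ by $\La\mapsto(\La,\La^\dagger)$ form a tight sequence, and any of its limit points proves the Claim.

\medskip
For $l\geq0$, let $E_l=\{\La:p^l\kappa\La\subset\La\}$, and let $E$ be the increasing union of these sets. The condition defining $E_l$ is unchanged when an invertible diagonal matrix is applied to $\La$.

Fix $l$. The minimal polynomial $f_l$ of $p^l\kappa$ has no root in $\ZZ_p$. By compactness, there exists $r$ such that $f_l$ has no root modulo $p^r$. Let $(\La,\La^\dagger)\in\mathscr R_r$ with $\La\in E_l$. By Equation \eqref{eq:commens}, we have $\La^\dagger\in E$. If $\La^\dagger$ were in $E_l$, then $p^l\kappa$ would act on the cyclic group \eqref{eq:cyclic} as the multiplication by an integer, which would be a root of $f_l$ modulo $p^r$. Hence $\La^\dagger\in E\smallsetminus E_l$, and the Claim gives
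\[
\mu(E_l)\leq\mu(E\smallsetminus E_l)\,.
\]
Letting $l\to+\infty$ yields $\mu(E)=0$.
\end{proof}

\section{Equidistribution of packets of divergent flats}\label{sec:proof}

\noindent{\bf Proof of Theorem \ref{theo:main}.}
(1) Let $\nu_j$ be the law of $a_s\La$, where $s$ and $\La$ are independent and uniform in $\Pi(\La_j)$ and $\Pac(\La_j)$. By Equation \eqref{eq:core}, the first assertion amounts to $\nu_j\weakstar m_X$. We apply Proposition \ref{prop:criterion}. Condition (a) is clear, and (b) is the F{\o}lner property of the cores.

By Lemma \ref{lem:layer}, for every $R$, the probability that $\delta(a_s\La)<R$ tends to $0$. For each of the other values of $s$, Proposition \ref{prop:mean} shows that the mean number of nonzero lattice vectors in $[-\eps,\eps]^n$ is $(2\eps)^n+O_\eps(e^{-R/(2n)})$. By inclusion--exclusion, the mean number of lattice vectors in $\prod_i\{x_i:w_i<|x_i|\leq w_i+\eps\}$ is $(2\eps)^n+O_{w,\eps}(e^{-R/(2n)})$. Letting $j$ and then $R$ tend to infinity gives (c) with $C=2^n$.

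Assume that the second assertion fails. Up to extraction and to replacing $\phi$ by $-\phi$, there exist $\eps'>0$ and subsets of $\Pac(\La_j)$ of proportion at least $\eps'$ on which $\Leb_\La(\phi)/\vol\Pi(\La_j)>m_X(\phi)+\eps$. Define $\nu'_j$ as $\nu_j$, with $\La$ restricted to these subsets. Then $\nu'_j\leq\nu_j/\eps'$ and $(\nu'_j)$ satisfies (b). Its limit points are $A$-invariant probability measures bounded by $m_X/\eps'$, hence equal to $m_X$ by ergodicity. This contradicts Equation \eqref{eq:core}.

\smallskip
(2) Assume that $\iota(\La_j)\leq K$ along a subsequence. By Equation \eqref{eq:glue}, every lattice $\La$ on a flat of these packets has $\covol\La_I\leq\sqrt K$ for some proper $I$. By Minkowski's theorem, all these flats lie in the closed null set $Z_R$, for some $R$ depending only on $K$. So every limit of multiples of the measures is carried by $Z_R$, and cannot be $m_X$.\hfill$\Box$

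\medskip\noindent{\bf Proof of Corollary \ref{coro:count}.}
Each flat in $\Div(d)$ contains exactly one lattice $\La=d^{1/n}L$, where $L$ contains $\ZZ^n$ with index $d$ and meets each axis in $\ZZ$. Any lattice containing $\ZZ^n$ is, in a unique way, the image of such an $L$ by $\diag(k_1,\dots,k_n)^{-1}$ with positive integers $k_i$. By the classical count of lattices of given index,
\[
\sum_{d\geq1}\frac{\card\Div(d)}{d^z}=\frac{\zeta(z)\zeta(z-1)\cdots\zeta(z-n+1)}{\zeta(z)^n}\,.
\]
This is the product of $\zeta(z-n+1)$ and of a Dirichlet series which converges absolutely at $z=n$. The counting statement follows.

Fix $\theta\in\;]0,\frac1n[$, and call $L$ {\it good} if $[L_I:\ZZ^I]\leq d^\theta$ for every proper $I$. This property depends only on the packet, and it suffices to test it when $\card I=n-1$. For such an $I$, the index $k=[L_I:\ZZ^I]$ equals $[\ZZ^I:\pi_IL^*]$, and it divides $d$. Given $k$, there are $k^{n-2}d^{o(1)}$ choices for $\pi_IL^*$. For each one, $L^*$ is determined by a homomorphism from $\pi_IL^*$ to $\ZZ/\frac dk\ZZ$, which leaves $(d/k)^{n-1}$ choices. Hence at most $d^{n-1-\theta+o(1)}$ lattices $L$ are not good. The cyclic packet shows that $\card\Div(d)\geq\varphi(d)^{n-1}$, so their proportion tends to $0$.

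Let $\sigma_i=s_i+\frac1n\ln d$, so that $\sum\sigma_i=\ln d$. Then $v(I)+s(I)=\sigma(I)-\ln[L_I:\ZZ^I]$. In particular, $\Pi(\La)$ is contained in the simplex $\{\min_i\sigma_i\geq0\}$, of volume $V_d=(\ln d)^{n-1}/(n-1)!$. For $\phi\in C_c(X)$, the function $s\mapsto\phi(a_s\La)$ vanishes outside a bounded neighborhood of this simplex, so $\Leb_\La(\phi)=O_\phi(V_d)$ for every $L$.

If $L$ is good, then $\Pi(\La)$ contains $\{\min_i\sigma_i\geq\theta\ln d\}$, of volume $(1-n\theta)^{n-1}V_d$, and $\iota(\La)\geq d^{1-2\theta}$. Since Theorem \ref{theo:main} (1) holds for every sequence, it holds uniformly over the good packets as $d\to+\infty$. Letting $\theta\to0$ concludes the proof.\hfill$\Box$

\section{Equidistribution of the twists in a single coordinate}\label{sec:sparse}

Let $H$ be the hyperplane $x_1=0$.

\begin{theo}\label{theo:onecoord}
Let $n\geq3$. Let $(\La_j)$ be lattices in $X$ that are rational along $1$, such that $q_1(\La_j)$ has at most $\omega$ distinct prime factors, for a fixed $\omega\geq1$. Let $(F_j)$ be a F{\o}lner sequence in $\aaa$. Let $\nu_j$ be the law of the first twist of $a_s\La_j$ by $t$, where $s$ and $t$ are independent and uniform in $F_j$ and $\widehat\ZZ^\times$.

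Then $\nu_j\weakstar m_X$ if and only if, for every $R$, the proportion of $s\in F_j$ for which $a_s\La_j$ or its dual has a nonzero vector of norm at most $R$ in $H$ tends to $0$.
\end{theo}

\begin{proof}
For $\La$ rational along $1$, let $\La'=\La\cap H$, and let $\La''$ be the projection of $\La$ to $H$. These two lattices are unchanged by twisting, and $\La^*\cap H$ is the dual of $\La''$ in $H$. The condition is therefore necessary, since $Z_R$ and its image by duality are closed null sets.

For the converse, Conditions (a) and (b) of Proposition \ref{prop:criterion} are clear. Fix $\eps$ and $w$, and let $\La=a_s\La_j$ be such that neither $\La'$ nor $(\La'')^*$ has a nonzero vector of norm at most $R$. To get (c), it suffices to bound the probabilities of the two events, with respect to $t$, by $O_\omega(\eps^n)+o(1)$. Here $o(1)$ tends to $0$ as $R\to+\infty$, uniformly in $\La$.

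Let $q=q_1(\La)$ and $h=1/\covol\La''$. There is a surjective homomorphism $\chi:\La''\to\frac1q\ZZ/\ZZ$, with kernel $\La'$, such that the twist of $\La$ by $t$ is
\[
\{(h\,y,\,x):\ x\in\La'',\ y\in t\chi(x)\}\,.
\]
By Minkowski's theorem, both $h$ and $q/h=\covol\La'$ are $\gg R^{n-1}$. By transference, the Euclidean covering radius $\rho$ of $\La''$ is $O(1/R)$. Hence a cube in $H$ of side $\ell\geq\rho$ contains $O(\ell^{n-1}h)$ points of $\La''$. If $\chi(x)$ has order $d$, then $t\chi(x)$ is uniform among the $\varphi(d)\geq2^{-\omega}d$ elements of order $d$.

Consider a nonzero vector $(hy,x)$ of norm at most $\eps$ in a twist of $\La$. For $R$ large, we have $x\neq0$ and $x\notin\La'$, so $d>1$ and $y\neq0$. Given $x$, the probability that such a $y$ exists is thus at most $2\eps d/(h\varphi(d))\ll_\omega\eps/h$. Summing over $x$ gives $O_\omega(\eps^n)$.

Now let $x$ be one of the $O(\eps^{n-1}h)$ points of $\La''$ in the projection of $w+\,]0,\eps[^n$. The probability that the twist has a vector in this cube above $x$ is at most
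\[
\frac1{\varphi(d)}\card\Big\{k\in\ZZ:\ w_1<\frac{hk}d<w_1+\eps\Big\}\ll_\omega\min\Big\{\frac\eps h+\frac1d\,,\ \frac{w_1+1}h\Big\}\,.
\]
The points $x$ with $d\geq h/\eps$ contribute $O_\omega(\eps^n)$. It remains to show that the other points number $o(h)$.

Let $K=(\eps q/h)^{1/\omega}$, which tends to infinity with $R$. If $d<h/\eps$, then $q/d$ is divisible by a prime power larger than $K$. So $x$ lies in one of at most $\omega$ sublattices $M$ of $\La''$ of index larger than $K$: for a prime $p$ dividing $q$, take the kernel of $q\chi$ modulo the least power of $p$ exceeding $K$, whenever this power divides $q$.

The lattice $\La''$ is generated by its vectors of Euclidean length at most $2\rho$. The balls in a connected Cayley graph of $\La''/M$ grow strictly until they fill it. So at least $\min\{K,\lfloor1/\rho\rfloor\}$ cosets of $M$ have a representative of norm at most $2$. The corresponding translates of the set of points of $M$ in our cube are disjoint, and lie in a cube of side $5$. Hence this set has $O(h/\min\{K,1/\rho\})=o(h)$ elements.
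\end{proof}

\noindent{\bf Proof of Theorem \ref{theo:sparse}.}
The lattices $\La_q(t,b)$ are the first twists of $\La=\La_q(1,b)$, and $q_1(\La)=q$. With $\sigma_i=s_i+\frac1n\ln q$, the core is the simplex $\{\sigma_i\geq0,\ \sum\sigma_i=\ln q\}$. By Equation \eqref{eq:core}, we may apply Theorem \ref{theo:onecoord} with these cores as F{\o}lner sequence.

The shortest vector of $a_s\La\cap H$ has norm $\min_{i\geq2}e^{\sigma_i}$, which exceeds $R$ outside a vanishing proportion of the core. The vectors of $(a_s\La)^*\cap H$ are the $(e^{-\sigma_i}x_i)_{i\geq2}$ with $x\in\ZZ^{n-1}$ and $\sum b_ix_i\equiv0\bmod q$. If a nonzero one has norm at most $R$, where $R\geq1$, then $z(b)\leq R^{n-1}q\,e^{-\sigma_1}$. When $\ln z(b)/\ln q\to1$, this forces $\sigma_1=o(\ln q)$, which holds on a vanishing proportion of the core.

Conversely, assume that $z(b)\leq q^{1-\theta}$ along a subsequence, for some $\theta>0$, and let $x$ realize $z(b)$. The inequalities $\sigma_i\geq\ln\max\{1,|x_i|\}$ for $i\geq2$ hold on a proportion at least $\theta^{n-1}$ of the core. There, $(a_s\La)^*\cap H$ has a nonzero vector of norm at most $1$.\hfill$\Box$

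\section{Joint equidistribution of cyclic packets}\label{sec:mixing}

As in Khayutin's work \cite{Kha}, we combine the classification of joinings with an upper bound on correlations. Here the bound is elementary because $n\geq3$.

Let $q$ be prime, and let $L_c=\{x\in\ZZ^n:\sum c_ix_i\equiv0\bmod q\}$. The dual of $a_s\La_q(c)$ is $Y^{-1}L_c$, where $Y=\diag(Y_1,\dots,Y_n)$ and $Y_i=q^{1/n}e^{s_i}$. The core is defined by $\min_iY_i\geq1$.

\begin{lemm}\label{lem:pair}
Let $u\in(\FF_q^\times)^n$, $R\geq2$ and $\eps\in\;]0,1]$. Assume that $Y_1\cdots Y_n=q$ and $\min_iY_i\geq R$. The proportion of $c\in(\FF_q^\times)^n$ such that $\sys(Y^{-1}L_c)\leq\eps$ and $\sys(Y^{-1}L_{cu})\leq\eps$ is
\[
O\big(\eps^{2n}+R^{-1}+\hgt(u)^{-1/4}\big)\,.
\]
\end{lemm}

\begin{proof}
We consider nonzero $x,x'\in\ZZ^n$ with $|x_i|,|x'_i|\leq\eps Y_i<q$, and bound the probability that $x\in L_c$ and $x'\in L_{cu}$. Each of these events has probability at most $\frac1{q-1}$. There are $O(q/R)$ such vectors with a zero coordinate, and they contribute $O(1/R)$.

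Assume from now on that no coordinate vanishes. If $(u_ix'_i)$ and $(x_i)$ are not proportional modulo $q$, the probability of the two events is at most $(q-1)^{-2}$. These pairs contribute $O(\eps^{2n})$.

For $\lambda\in\FF_q^\times$, let $r_i(\lambda)$ be the number of pairs of integers $(y,y')$ with $0<|y|,|y'|\leq Y_i$ and $y'\equiv\lambda y\bmod q$. The proportional pairs contribute at most
\[
\frac1{q-1}\sum_\lambda\prod_ir_i(\lambda/u_i)\ll\sum_\lambda\prod_i\frac{r_i(\lambda/u_i)}{Y_i}\,.
\]
The planar lattice $\{y'\equiv\lambda y\}$ has covolume $q$ and first minimum $\hgt(\lambda)\leq\sqrt q$. Hence $r_i(\lambda)/Y_i\ll\hgt(\lambda)^{-1}+Y_i/q$. We may assume that $Y_1$ is the largest of the $Y_i$. For $i\geq2$ we then have $Y_i\leq\sqrt q$, so $r_i(\lambda)/Y_i\ll\hgt(\lambda)^{-1}$. With $h_i=\hgt(\lambda/u_i)$, the contribution is therefore
\[
\ll\sum_\lambda\frac1{h_1\cdots h_n}+\frac{Y_1}q\sum_\lambda\frac{r_n(\lambda)}{Y_n}\,.
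\]
The second term is at most $4Y_1Y_n/q\leq4/R$, since $n\geq3$. For the first term, we have $\hgt(u)\leq(\max h_i)^2$. Again since $n\geq3$, this gives
\[
h_1\cdots h_n\geq(\max h_i)^{1/2}(\min h_i)^{5/2}\geq\hgt(u)^{1/4}(\min h_i)^{5/2}\,.
\]
There are at most $4T^2$ elements of height at most $T$, so $\sum_\lambda\hgt(\lambda)^{-5/2}=O(1)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theo:mixing}.}
Let $\nu_q$ be the law of $(Y^{-1}L_{cu^1},\dots,Y^{-1}L_{cu^k})$, with $s$ uniform in the core and $c$ uniform. By duality and by the argument giving Equation \eqref{eq:core}, the convergence in the statement is equivalent to $\nu_q\weakstar m_X^{\otimes k}$. By Theorem \ref{theo:main}, the marginals of $\nu_q$ converge to $m_X$. So $(\nu_q)$ is tight, and each limit point $\nu$ is an $A$-invariant probability measure with marginals $m_X$.

Let $\alpha\neq\beta$ and $u=u^\beta/u^\alpha$. Assume that $\hgt(u)$ is bounded along a subsequence. After a further extraction, $u$ is proportional modulo $q$ to a fixed vector $w$ of nonzero integers. Then $\diag(w)L_{cu^\beta}\subset L_{cu^\alpha}$. This inclusion defines a closed null subset of $X^2$, so the condition of the theorem is necessary.

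Conversely, assume that $\hgt(u)\to+\infty$, and let $\nu'$ be the projection of $\nu$ to the factors $\alpha$ and $\beta$. Lemmas \ref{lem:layer} and \ref{lem:pair} give
\begin{equation}\label{eq:pair}
\nu'\{(\La,\La'):\sys\La<\eps,\ \sys\La'<\eps\}\ll\eps^{2n}\,.
\end{equation}
Let $A'$ be a lattice in $A$. Since $m_X$ is $A'$-ergodic, almost every $A'$-ergodic component of $\nu'$ has marginals $m_X$. It is therefore carried by an orbit of a group $L$ as in Theorem \ref{theo:EL}. The Lie algebra of $L$ projects onto both factors and is normalized by $A'$. By Goursat's lemma, either the component is $m_X\otimes m_X$, or this Lie algebra is the graph of an automorphism of $\mathfrak{sl}_n(\RR)$ commuting with $\Ad(A')$. Such an automorphism preserves each root space, so it is the conjugation by a diagonal matrix $\gamma$.

In this second case, the component is carried by finitely many orbits $\{(gx,\gamma g\gamma^{-1}x'):g\in G\}$ of finite volume. For each of them, a finite index subgroup of the stabilizer of $x$ preserves $\gamma^{-1}x'$. The $\ZZ$-span of this subgroup has finite index in $\operatorname{End}(x)$. Applying it to a nonzero vector of $\gamma^{-1}x'$ shows that $\gamma^{-1}x'$ contains $\lambda x$ for some real $\lambda\neq0$. Hence $\lambda\gamma\La\subset\La'$ for all $(\La,\La')$ in the orbit. So there exists $K\geq1$ such that $\sys\La'\leq K\sys\La$ almost surely for this component.

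If the components of the second kind had positive total mass, this would remain true for those with a fixed value of $K$. The left hand side of Equation \eqref{eq:pair} would then be $\gg m_X\{\sys<\eps/K\}\gg\eps^n$ for all small $\eps$, a contradiction. Hence $\nu'=m_X\otimes m_X$.

Finally, $m_X\otimes m_X$ is $A'$-ergodic. So almost every $A'$-ergodic component of $\nu$ projects to $m_X\otimes m_X$ on each pair of factors. The Lie algebra given by Theorem \ref{theo:EL} then projects onto each pair of factors of $\mathfrak{sl}_n(\RR)^k$. As $\mathfrak{sl}_n(\RR)$ is perfect, taking brackets shows that it is the whole of $\mathfrak{sl}_n(\RR)^k$. Thus $\nu=m_X^{\otimes k}$.\hfill$\Box$

\end{document}
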